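\documentclass{amsart}
\usepackage{amsmath,amssymb}
\renewcommand\theenumi{\alph{enumi}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\N}{\mathcal{N}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\on}{\operatorname}
\newcommand{\dbar}{\overline{\partial}}

\begin{document}

\title[Instanton homology and quantum cohomology]{Instanton Floer homology
and quantum cohomology of moduli of bundles in higher rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the $U(N)$ instanton Floer homology of $S^1\times\Sigma$ is
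isomorphic as a ring to the quantum cohomology of the moduli space of stable
bundles of rank $N$ and fixed determinant of coprime degree on $\Sigma$, for
every rank $N\ge2$ and every genus $g\ge2$. The isomorphism comes from an
equality between Donaldson invariants of $S^2\times\Sigma$, for large area of
the sphere, and Gromov-Witten invariants of the moduli space. In rank two these
results are due to Mu\~noz \cite{Mu1}, \cite{Mu2}, \cite{Mu3} and, by a
different method, Dostoglou-Salamon \cite{DS} and Salamon \cite{Sa}.
\end{abstract}

\maketitle
\tableofcontents

Let $\Sigma$ be a compact Riemann surface of genus $g\ge2$, let $N\ge2$ and $d$
be coprime, and let $\N$ be the moduli space of stable bundles on $\Sigma$ of
rank $N$ with fixed determinant of degree $d$. The cohomology ring of $\N$ has
two natural deformations. One is the small quantum cohomology
$QH(\N)=H(\N,\C)[q]$, $\deg q=4$, which counts spheres in $\N$. The other is the
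instanton Floer ring $V^N_{g,d}$ of $S^1\times\Sigma$ \cite{KM}, \cite{DX},
which counts anti-self-dual connections. We construct a ring isomorphism
$$ \kappa: V^N_{g,d}\to QH(\N)/\big((\sigma q)^N-1\big), $$
where $\sigma=\pm1$ accounts for orientation conventions. It sends the
$\mu$-classes to the corresponding Atiyah-Bott generators, with the possible
exception of one generator in genus two. The main step is an adiabatic limit
theorem
$$ D_e(a_1,\ldots,a_k)=\langle a_1,\ldots,a_k\rangle_e $$
equating Donaldson invariants of $S^2\times\Sigma$ with Gromov-Witten invariants
of $\N$ of degree $e$.

This is the ring version of the Atiyah-Floer conjecture for $S^1\times\Sigma$,
see Donaldson \cite{Do3} and Bershadsky-Johansen-Sadov-Vafa \cite{BJSV}. For
$N=2$ Mu\~noz found presentations of both rings and compared them, while
Dostoglou and Salamon analyzed limits of instantons as $\Sigma$ shrinks. For
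$N>2$ the dimension of $V^N_{g,d}$ is known by Daemi-Xie \cite{DX}, and
compactness results for the shrinking limit were obtained by Duncan \cite{Du}.
The ring isomorphism is stated as an expectation in Daemi-Iida-Scaduto
\cite[Section 1]{DIS}. For finite-dimensional quotients, the comparison of
gauged invariants at large area with Gromov-Witten invariants is due to
Gaio-Salamon \cite{GS} and Woodward \cite{Wo}.

We neither compute the rings nor take limits of instantons as $\Sigma$ shrinks.
Instead we fix a large area and lift a generic inhomogeneous term for maps to
$\N$ to a perturbation of the equation $F^{0,2}=0$ that is equivariant for the
{\em complex} gauge group. A perturbed instanton then determines an exact
solution of the perturbed Cauchy-Riemann equation. This perturbation is
unbounded, and has to be truncated before it can be used in Donaldson theory. An
a priori estimate (Proposition \ref{apriori}) shows that a truncation at
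sufficient height has no effect on the solutions being counted.

\section{Gromov-Witten and Donaldson invariants}

\subsection{Stable bundles on a curve}

We begin with standard facts, for which see Atiyah-Bott \cite{AB}, Donaldson
\cite{Do1} and Ramanan \cite{Ra}. Give $\Sigma$ a conformal metric of area one.
Let $\A$ be the space of unitary connections with fixed determinant on a
Hermitian bundle of rank $N$ and degree $d$, with metric $H$. We identify
connections with their $\dbar$-operators. All gauge transformations, unitary or
complex, have determinant one. The letter $F$ denotes the trace-free part of the
curvature, and {\em flat} means $F=0$. Semistable bundles are stable, and we call
all others {\em unstable}.

The quotient map $\pi:\A^s\to\N$ from the stable locus is holomorphic. The space
$\N$ is a Fano manifold of dimension $n=(N^2-1)(g-1)$ with $c_1(\N)=2[\omega]$,
where $\omega$ is a K\"ahler form generating $H^2(\N,\Z)$. The {\em degree} of
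$u:S^2\to\N$ is $\int u^*\omega$, and energy is normalized to equal the degree on
holomorphic maps. The unstable locus is a countable union of submanifolds of real
codimension at least $2(N-1)(g-1)+2\ge2N$. There is a constant $c_0>0$ such that
\begin{equation}\label{gap}
\Vert F_a\Vert_{L^2(\Sigma)}\ge 2c_0\quad\text{for all unstable } a .
\end{equation}
For $a\in\A^s$ there is a unique metric $K$ with $\det K=\det H$ such that the
Chern connection of $(\dbar_a,K)$ is flat. We write
\begin{equation}\label{defs}
H=Ke^{s(a)},\qquad \on{tr}s(a)=0 .
\end{equation}
By the implicit function theorem $a\mapsto s(a)$ is smooth from $L^p$ to $L^p_1$.
We take $p=8$ throughout.

Let $\E\to\N\times\Sigma$ be a universal bundle and let $c_r$ be the rational
Chern classes of $\E\otimes(\det\E)^{-1/N}$. The ring $H(\N,\C)$ is generated by
$$ \alpha_r=c_r/[\Sigma],\qquad \psi_r^i=c_r/\gamma_i,\qquad
\beta_r=c_r/[\on{pt}],\qquad 2\le r\le N, $$
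of degrees $2r-2,2r-1,2r$, where $\gamma_1,\ldots,\gamma_{2g}$ is a basis of
$H_1(\Sigma)$. The same formulas define gauge-equivariant classes on $\A$, and
the $\mu$-classes of gauge theory. We use one normalization for all of these.

\begin{definition} {\rm (Admissible generators)}
The {\em exceptional case} is the case $g=2$, $d\equiv\pm1 \pmod N$. The
{\em admissible generators} are the classes $\alpha_r,\psi_r^i,\beta_r$, except
that $\beta_N$ is omitted in the exceptional case.
\end{definition}

\begin{lemma}\label{generate}
In the exceptional case $\beta_N\in H(\N,\C)$ is a polynomial in the admissible
generators.
\end{lemma}

\begin{proof}
This is the lowest Mumford relation. After dualizing and tensoring with a line
bundle we may assume $d=-1$. Let $\mathcal L$ be a normalized Poincar\'e bundle on
$\on{Jac}(\Sigma)\times\Sigma$ and $\theta$ the theta class. By stability the
first direct image $R$ of $\E\otimes\mathcal L$ on $\N\times\on{Jac}(\Sigma)$ is a
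vector bundle of rank $N+1$, so $c_{N+2}(R)=0$. Work modulo the ideal generated
by the admissible generators, and let $x_i$ be formal roots of $1+\beta_N$. By
Grothendieck-Riemann-Roch $\on{ch}(R)=(1+1/N+\theta)\sum_i e^{x_i}$. Since
$\int\theta^2=2$,
$$ \int_{\on{Jac}(\Sigma)}c(R)=\prod_i(1+x_i)^{1+1/N}
\Big(\sum_i\frac1{1+x_i}\Big)^2 .$$
The part of degree $N$ in the $x_i$ is $(-1)^N(N-1)\sum_i x_i^N$, a non-zero
multiple of $\beta_N$. So $\beta_N$ lies in the ideal, and the claim follows by
comparing degrees.
\end{proof}

\begin{definition} {\rm (Loci of small defect)}
The {\em defect} of a bundle $Q$ on $\Sigma$ of rank $r$ is
$\on{def}(Q)=rd-N\deg Q$. For $0<l<N$ let $Y_l\subset\N$ be the closed subvariety
of bundles having a proper non-zero subbundle of defect at most $l$. For $l\ge N$
set $Y_l=\N$.
\end{definition}

\begin{lemma}\label{defect} Let $l\ge1$.
\begin{enumerate}
\item {\rm (Codimension)} $4l+\on{codim}_{\mathbb R}Y_l>\deg a$ for every
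admissible generator $a$.
\item {\rm (Rational curves)} Every holomorphic sphere in $\N$ of degree $l$ is
contained in $Y_l$.
\end{enumerate}
\end{lemma}

\begin{proof}
Both claims are clear for $l\ge N$, so let $l<N$.

(a) The stack of pairs $Q\subset E$ with $Q$ of rank $r$ is smooth, and its
dimension exceeds that of the stack of bundles by
$\chi(\on{Hom}(Q,E/Q))=\on{def}(Q)-r(N-r)(g-1)$. So for the corresponding part of
$Y_l$ the left-hand side is at least
$$ 4l-2\on{def}(Q)+2r(N-r)(g-1)\ge 2N\ge\deg a .$$
Equality throughout requires $a=\beta_N$, $g=2$, $l=\on{def}(Q)=1$ and
$r\in\{1,N-1\}$. Then $d\equiv\pm1\pmod N$, and $\beta_N$ is not admissible.

(b) We use the degree formula of Sun \cite[Section 2]{Sun}. Pull back $\E$ to
$\mathbb P^1\times\Sigma$. Let $m_1>\cdots>m_t$ be the distinct degrees in its
splitting on a general $\mathbb P^1\times\{x\}$, and let
$E_1\subset\cdots\subset E_t$ be the associated relative Harder-Narasimhan
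filtration. The formula states that for general $z\in\mathbb P^1$
$$ l=N\sum_{i=1}^t k_i+\sum_{i=1}^{t-1}(m_i-m_{i+1})
\on{def}(E_i|_{\{z\}\times\Sigma}), $$
where $k_i=c_2((E_i/E_{i-1})(-m_i))\ge0$. The defects are positive by stability.
Since $0<l<N$ we have $t>1$, so $E_1|_{\{z\}\times\Sigma}$ is a proper subbundle of
defect at most $l$. As $Y_l$ is closed, the claim follows.
\end{proof}

\subsection{Gromov-Witten invariants with fixed markings}

From now on fix $e\ge0$, distinct points $p_1,\ldots,p_k\in S^2$, and admissible
generators $a_1,\ldots,a_k$ whose degrees $\delta_j$ satisfy
$\sum\delta_j=2n+4e$. Define $\langle a_1,\ldots,a_k\rangle_e$ by
$$ \int_\N a_1\star\cdots\star a_k=\langle a_1,\ldots,a_k\rangle_e\,q^e .$$
After multiplying $a_j$ by a positive integer we may assume, by Thom's theorem,
that it is dual to a closed oriented submanifold $Z_j\subset\N$. An
{\em inhomogeneous term} is a section $\nu$ of
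$\Lambda^{0,1}T^*S^2\boxtimes T\N$ over $S^2\times\N$. Let $\M_\nu$ be the set of
maps $u:S^2\to\N$ of degree $e$ with
\begin{equation}\label{CR}
\dbar u=\nu(z,u)
\end{equation}
and $u(p_j)\in Z_j$ for all $j$. Since $\N$ is monotone, Ruan-Tian \cite{RT} show
that $\langle a_1,\ldots,a_k\rangle_e$ is the signed count of such maps for a
generic almost complex structure and generic $\nu$. (If $k<3$, add markings
without constraint.) We need to keep the integrable complex structure.

\begin{proposition}\label{generic}
There are arbitrarily small inhomogeneous terms $\nu$, vanishing near
$p_1,\ldots,p_k$, with the following properties.
\begin{enumerate}
\item {\rm (No degenerate solutions)} Let $l_0,\ldots,l_k\ge0$ be integers, not
all zero. There is no solution of \eqref{CR} of degree $e-\sum_{j\ge0} l_j$ such
that, for each $j\ge1$, $u(p_j)\in Z_j$ if $l_j=0$ and $u(p_j)\in Y_{l_j}$ if
$l_j>0$.
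\item {\rm (Counting)} The set $\M_\nu$ is finite and transversally cut out, and
its signed count is $\langle a_1,\ldots,a_k\rangle_e$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\nu$ vary among terms supported over a closed disk missing the $p_j$. An
element of the cokernel of the universal linearized operator, restricted to
sections vanishing at the $p_j$, vanishes on this disk and solves the adjoint
equation on $S^2-\{p_1,\ldots,p_k\}$. By unique continuation it is zero. So the
universal moduli spaces are smooth and their evaluation maps to $\N^k$ are
submersions. Stratify the $Y_l$ and apply Sard-Smale. The spaces in (a) have
expected dimension at most
$$ -4l_0+\sum_{j\ge1,\ l_j>0}
(\delta_j-4l_j-\on{codim}_{\mathbb R}Y_{l_j}), $$
which is negative by Lemma \ref{defect} (a). This proves (a) and transversality.

Consider a sequence of constrained solutions for data $(J_i,\nu_i)$ converging to
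the integrable structure and $\nu$. If the Gromov limit had bubbles, then by Lemma
\ref{defect} (b) its principal component would violate (a). Hence $\M_\nu$ is
compact, and the count does not change when the data are replaced by nearby
generic data.
\end{proof}

We fix such a $\nu$, so small that every map with $|\dbar u|\le\sup|\nu|$ has
non-negative degree and energy at most $\deg u+1$.

\subsection{Donaldson invariants of the ruled surface}

Let $X=S^2\times\Sigma$, with {\em fibers} $\Sigma_z=\{z\}\times\Sigma$. For a
connection $A$ on $X$ write $A_z=A|_{\Sigma_z}$. For a bundle $E\to X$ of rank $N$
and degree $d$ on the fibers set
$$ e(E)=\tfrac12c_1(E)^2-N\on{ch}_2(E)\in\Z .$$
Up to tensoring with line bundles from $S^2$ there is exactly one smooth bundle
$E_e$ with $e(E_e)=e$. We fix a product connection on $\det E_e$ and consider only
connections inducing it. If all $A_z$ are stable, then the map $u(z)=\pi(A_z)$
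satisfies
\begin{equation}\label{degree}
\deg u=e(E),
\end{equation}
since $c_1(\N)=c_2(\on{End}\E)/[\Sigma]$ by Grothendieck-Riemann-Roch. The moduli
space of anti-self-dual connections on $E_e$ has expected dimension $2n+4e$, and
each instanton bubble lowers $e$ by $N$. We use product metrics on $X$, with the
given metric on $\Sigma$, and denote the area of $S^2$ by $\rho$.

\begin{lemma}\label{stablefiber} {\rm (Existence of a stable fiber)}
If $\rho$ is sufficiently large in terms of $e$, then every connection on
$E_{e'}$, $e'\le e$, with $|F^+|\le c_0$ has a stable fiber.
\end{lemma}

\begin{proof}
By Chern-Weil $\Vert F\Vert^2_{L^2}\le Ce+2c_0^2\rho$. If all fibers are unstable
then $\Vert F\Vert^2_{L^2}\ge4c_0^2\rho$ by \eqref{gap}.
\end{proof}

\begin{definition} {\rm (Fiberwise perturbations and carriers)}
\begin{enumerate}
\item A {\em fiberwise perturbation} assigns to $z\in S^2$ and an $L^p$ connection
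on $\Sigma_z$ a continuous trace-free endomorphism-valued $(0,2)$-form of $X$
along $\Sigma_z$. It is required to be smooth, equivariant for unitary gauge
transformations, uniformly bounded, and zero near the unstable locus. It defines a
form $h(A)$ on $X$ and the {\em perturbed instanton equations}
\begin{equation}\label{ASD}
F_A^{0,2}=h(A),\qquad \Lambda F_A=0 .
\end{equation}
\item Choose disjoint closed disks $D_j\subset S^2$ around the $p_j$. A
{\em carrier} for $a_j$ is a closed gauge-invariant set $V_j$ of connections on
$D_j\times\Sigma$ that is a countable union of submanifolds of codimension at
least $\delta_j$, together with a lift $\tilde a_j$ of $a_j$ to equivariant
cohomology with support in $V_j$.
\end{enumerate}
\end{definition}

The usual geometric representatives of the $\mu$-classes are carriers. We will use
the following ones.

\begin{example}\label{carrier} {\rm (Complex-invariant carriers)}
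Let $V_j\subset\A$ be the union of $\pi^{-1}(Z_j)$ and the unstable locus. Since
$a_j$ vanishes on $\A-V_j=\pi^{-1}(\N-Z_j)$, it has a lift supported in $V_j$.
After adding the coboundary of a class on $\A-V_j$, we may assume that the lift
restricts on $\A^s$ to the Thom class of $\pi^{-1}(Z_j)$. As $\delta_j\le2N$,
pull-back under $A\mapsto A_{p_j}$ gives a carrier.
\end{example}

Add to \eqref{ASD} a small generic holonomy perturbation as in Kronheimer
\cite[Section 3]{Kr}, and let $M_e$ be the resulting moduli space of $L^p_1$
connections on $E_e$. The linearized equations with gauge fixing are a compact
perturbation of the complex-linear operator $\dbar_A^*+\dbar_A$ on $(0,1)$-forms.
This gives $M_e$ its {\em complex orientation}. Define
$$ D_e(a_1,\ldots,a_k)=\int_{M_e}\tilde a_1\cup\cdots\cup\tilde a_k .$$

\begin{proposition}\label{invariance}
For $\rho$ as in Lemma \ref{stablefiber}, the integrand has compact support. The
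number $D_e(a_1,\ldots,a_k)$ is independent of the product metric, the fiberwise
and holonomy perturbations, and the carriers.
\end{proposition}

Taking $h=0$ shows that $D_e$ is the Donaldson invariant of \cite{Kr}, \cite{DX}
in the chamber of large $\rho$, computed with the complex orientation.

\begin{proof}
Uhlenbeck compactness in the form of \cite[Section 3]{Kr} gives $L^p_1$
convergence away from finitely many points to an ideal solution. Its proof
requires that the perturbation be bounded in $L^\infty$, and that it converge in
$L^p$ whenever the connections converge locally uniformly off a finite set. Both
hold for $h$, the second by dominated convergence, since only finitely many fibers
meet the finite set.

A reducible connection has only unstable fibers. So $h$ vanishes on it, and by
Lemma \ref{stablefiber} it is not a solution. At an irreducible connection the
holonomy perturbations span a dense subspace of the self-dual forms. Hence for
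generic data, or a generic path of data, all moduli spaces are regular and
transverse to the strata of the carriers.

An ideal limit with $b\ge1$ bubbles satisfies all but at most $b$ of the
constraints. Even along a path of data, its underlying connection lies in a space
of dimension at most $1+2Nb-4Nb<0$. This gives compact support, and independence
of the metric and the perturbations by cobordism.

To compare two systems of carriers, replace the sets by their unions and change
one lift $\tilde a_j$ at a time. Two lifts differ by the coboundary $\delta c$ of a
class $c$ of positive degree on the complement of $V_j$. Let $W\subset M_e$ be the
set cut out by the $V_i$, $i\ne j$. The connections underlying its ideal limits lie
in spaces of dimension at most $\delta_j+2Nb-4Nb\le0$. So they form a countable
set, and have a single bubble, which lies over some $D_i$, $i\ne j$. Their
restrictions to $D_j\times\Sigma$ form a countable compact set outside $V_j$, which
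has a neighborhood $O$ on which $c$ vanishes. Then $\delta c$ is zero in cohomology
relative to $O$. Since the part of $W$ whose restriction lies outside $O$ is
compact, $\delta c$ contributes zero to the integral.
\end{proof}

\subsection{The Floer ring}

We quote the following from Kronheimer-Mrowka \cite{KM} and Daemi-Xie \cite{DX}.
Parts (a) and (b) are summarized in \cite[Section 2]{DIS}, whose grading we use.

\begin{theorem}\label{floer} {\rm (Properties of the Floer ring)}
\begin{enumerate}
\item {\rm (Generators)} The ring $V^N_{g,d}$ is supercommutative and
$\Z/4N$-graded. It is generated by $\alpha_r,\psi^i_r,\beta_r$ and an element
$\varepsilon$ of degree $-4d$ with $\varepsilon^N=1$. Every homogeneous relation in
$H(\N,\C)$ holds in $V^N_{g,d}$ up to terms of lower degree in
$\alpha_r,\psi^i_r,\beta_r$ with coefficients in $\C[\varepsilon]$.
\item {\rm (Trace)} Let $\tau_I:V^N_{g,d}\to\C$ be the pairing with the unit. The
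form $\tau_I(xx')$ is non-degenerate.
\item {\rm (Gluing)} For a monomial $z$ in the $\mu$-classes,
$\tau_I(\varepsilon^jz)$ is the Donaldson invariant of $X$ with insertion $z$, for
a product metric with a long neck and the bundle determined by the cycle
$d[S^2]+j[\Sigma]$.
\end{enumerate}
\end{theorem}

Let $y$ be the power of $\varepsilon$ of degree $4$. It generates the same cyclic
group as $\varepsilon$. By the dimension formula, $\tau_I(y^iz)$ vanishes unless
$\deg z=2n+4e$ with $e\ge0$ and $i+e\equiv0\pmod N$. In that case it is computed on
the bundle $E_e$.

\section{Perturbed instantons and maps to the moduli space}

In this section we attach a map $S^2\to\N$ to each perturbed instanton, and bound
the instanton in terms of the map. We use the round metric on $S^2$ of area
$\rho$. Subscripts $b$ and $f$ denote operators along the base and the fiber, both
taken with respect to the metrics of area one, so that
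$\Lambda=\rho^{-1}\Lambda_b+\Lambda_f$. Norms and integrals also refer to the
metrics of area one, and $\Delta$ is the non-positive Laplacian.

\subsection{Connections with stable fibers}

Let $A$ be a smooth connection over $\Omega\times\Sigma$, $\Omega\subset S^2$ open,
all of whose fibers are stable. Let $u(z)=\pi(A_z)$, define $K$ and $s$ on each
fiber by \eqref{defs}, and let $B$ be the Chern connection of $(\dbar_A,K)$. Thus
$B$ is flat on the fibers. In a local trivialization
$$ F_A^{0,2}=d\bar z\wedge(\partial_{\bar z}A_z^{0,1}-\dbar_{A_z}A_{\bar z}) .$$
So if brackets denote the class in $H^1(\Sigma_z,\on{End}_0E)=T_{u(z)}\N$, then
\begin{equation}\label{class}
[F_A^{0,2}]=\dbar u .
\end{equation}
We call $A$ {\em adapted} if $F_A^{0,2}$ is $K$-harmonic on each fiber. This
condition is invariant under complex gauge transformations.

\begin{lemma}\label{adapted} {\rm (Adapted connections)}
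\begin{enumerate}
\item If $A$ is adapted then $|\Lambda_bF_B|_K\le C|du|^2$, where $C$ depends only
on $\Sigma,N,d$.
\item The assignment $A\mapsto u$ is a bijection from complex gauge orbits of
adapted connections on $E_e$ to smooth maps $S^2\to\N$ of degree $e$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $z=x_1+ix_2$, and let $b_i$ be the restriction of $F_B(\partial_i,\cdot)$ to
the fibers. By the Bianchi identity $b_i$ is $d_{B_z}$-closed, and its class is
$\partial_iu$. The $(0,1)$-part of $b_1+ib_2$ is a multiple of the coefficient of
$F_A^{0,2}$. A one-form of pure type on $\Sigma$ is harmonic if and only if it is
closed. Hence $A$ is adapted if and only if $b_1,b_2$ are harmonic.

(a) By compactness of $\N$ we have $|b_i|\le C|\partial_iu|$. The Bianchi identity
gives $d_{B_z}F_B(\partial_1,\partial_2)=\pm(\nabla_1b_2-\nabla_2b_1)$.
Differentiating $d_{B_z}^*b_i=0$ shows that
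$d_{B_z}^*d_{B_z}F_B(\partial_1,\partial_2)$ is a pointwise bilinear expression in
$b_1,b_2$. These Laplacians are uniformly invertible, since flat connections are
irreducible and $\N$ is compact.

(b) Locally in $z$, lift $u$ to a smooth family $B_z$ of flat connections. The
components $\Phi_i$ of $B$ along the base are uniquely determined by the condition
that $b_i=\partial_iB_z-d_{B_z}\Phi_i$ be harmonic. Two lifts differ by a smooth
family of gauge transformations, unique up to the center $\Z/N$. So the local
connections glue to a connection on a $PU(N)$-bundle, which by \eqref{degree} is
the projectivization of $E_e$. Two such connections on $E_e$ with the same $u$ are
gauge equivalent locally in $z$, and hence globally since $S^2$ is simply
connected.
\end{proof}

\subsection{Truncated perturbations and base points}

For $A_z$ stable let $h_\nu(A)|_{\Sigma_z}$ be the $K$-harmonic representative of
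$\nu(z,\pi(A_z))$. This is equivariant for complex gauge transformations, and its
$H$-norm is bounded in terms of $\sup_{\Sigma_z}|s|$.

\begin{definition} {\rm (Truncation)}
Let $\zeta:\mathbb R\to[0,\infty)$ be smooth, zero on $(-\infty,0]$, and tend to
$\infty$ at $+\infty$. Let $\chi:\mathbb R\to[0,1]$ be smooth, equal to $1$ near
$0$ and to $0$ on $[1,\infty)$. For $T\ge1$ and $a\in\A^s$ set
$$ \chi_T(a)=\chi\big(\Vert\zeta(|s(a)|^2-T^2)\Vert^p_{L^p_1(\Sigma)}\big) .$$
Let $h_T=\chi_T\,h_\nu$ on stable fibers and $h_T=0$ on unstable ones. A
{\em $T$-instanton} is a solution of \eqref{ASD} with $h=h_T$.
\end{definition}

We have $\chi_T(a)=1$ if $\sup|s(a)|\le T$. By Sobolev embedding $\chi_T$ is
supported in a set $\{\sup|s|\le T'\}$, and this set is closed in $\A$. Indeed, a
convergent sequence in it has the form $g_i(b_i)$, where the $b_i$ lie in a compact
set of smooth flat connections and $g_i^{\pm1}$ are uniformly bounded. The elliptic
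estimate for $\dbar$ bounds $g_i$ in $L^p_1$, and a limit of the $g_i$ identifies
the limit of the sequence with a stable bundle. Therefore $h_T$ is a fiberwise
perturbation. Since $h_T(A)$ has at least the H\"older regularity of $A$, elliptic
bootstrapping shows that $T$-instantons are smooth in a suitable gauge.

Unstable fibers play the role of base points of a quasimap, as in the algebraic
setting of Nesterov \cite{Ne}.

\begin{proposition}\label{base} {\rm (The map underlying a $T$-instanton)}
Let $\rho$ be as in Lemma \ref{stablefiber} and let $A$ be a $T$-instanton on
$E_{e'}$, $e'\le e$.
\begin{enumerate}
\item The set of {\em base points}, that is, of $z$ with $A_z$ unstable, is finite.
On its complement $A$ is adapted, and $u=\pi(A_z)$ satisfies
$\dbar u=\chi_T(A_z)\nu(z,u)$. The map $u$ extends holomorphically over the base
points.
\item Each base point $z$ has a {\em length} $l_z\ge1$ such that
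$u(z)\in Y_{l_z}$ and $\deg u+\sum_zl_z=e'$.
\item If $w$ is a coordinate centered at a base point $z$, then
$|s|\le2\sqrt N\,l_z\log(1/|w|)+O(1)$ as $w\to0$.
\end{enumerate}
\end{proposition}

\begin{proof}
The set of base points is closed, and $h_T(A)$ vanishes over a neighborhood of it.
There $\dbar_A$ is integrable, so the set is analytic. It is therefore finite or
all of $S^2$. In the second case $A$ is anti-self-dual, contrary to Lemma
\ref{stablefiber}. The equation for $u$ follows from \eqref{class}.

Near a base point apply the procedure of Langton \cite{La}. Let $Q$ be the quotient
of $E|_{\Sigma_z}$ by its maximal destabilizing subbundle, and replace $E$ by the
kernel $E'$ of $E\to Q$. Then $E'$ is locally free and $wE\subset E'\subset E$. We
have $c_1(E')=c_1(E)-\on{rk}(Q)[\Sigma]$ and
$\on{ch}_2(E')=\on{ch}_2(E)-\deg Q$, so
$$ e(E')=e(E)-\on{def}(Q),\qquad \on{def}(Q)\ge1 .$$
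Moreover $Q$ is a subbundle of $E'|_{\Sigma_z}$. Langton's theorem states that after
finitely many steps one reaches a bundle $E''$ whose fiber at $z$ is semistable,
hence stable. This extends $u$. Let $l_z$ be the sum of the defects removed. The
last step shows that $u(z)\in Y_{l_z}$, and \eqref{degree} gives the formula in (b).

There are at most $l_z$ steps, so $w^{l_z}E\subset E''\subset E$. The eigenvalues of
$H$ with respect to a smooth fiberwise flat metric on $E''$ therefore lie between
$c|w|^{2l_z}$ and $C$. Taking the trace-free part of the logarithm gives (c).
\end{proof}

\subsection{An estimate independent of the truncation}

\begin{proposition}\label{apriori} {\rm (A priori estimate)}
Let $\rho$ be sufficiently large in terms of $e$, and let $D'\Subset D\subset S^2$
be disks. There is a constant $C_1$, independent of $T$, such that every
$T$-instanton on $E_{e'}$, $e'\le e$, with no base point in $D$ satisfies
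$$ \sup_{D'\times\Sigma}|s|\le C_1\big(1+\Vert du\Vert^2_{L^p(D)}\big) .$$
\end{proposition}

\begin{proof}
Below $c,C>0$ depend only on $\Sigma,N,d$. Away from the base points
$F_A^{1,1}=F_B^{1,1}+\dbar(e^{-s}\partial_Be^s)$. Pair the equation
$(\Lambda_b+\rho\Lambda_f)F_A=0$ with $s$ and use $\Lambda_fF_B=0$. This gives the
identity of Donaldson \cite{Do2} and Simpson \cite{Si},
\begin{equation}\label{bochner}
\tfrac14(\Delta_b+\rho\Delta_f)|s|^2=Q_b+\rho Q_f+\on{tr}(i\Lambda_bF_B\,s) .
\end{equation}
Here, in a $K$-unitary eigenframe of $s$ with eigenvalues $\lambda_i$,
$$ Q_\bullet=\sum_{i,j}\Psi(\lambda_j-\lambda_i)\,
|(\partial_{B,\bullet}s)_{ij}|^2,\qquad \Psi(t)=(e^t-1)/t .$$
The identity is a sum of two computations on complex curves, one along the base and
one along the fiber, so it does not require $\dbar_A$ to be integrable. Keeping only
the terms with $i=j$ gives
\begin{equation}\label{kato}
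\big|d_\bullet|s|^2\big|^2\le8|s|^2Q_\bullet .
\end{equation}

Set $\phi(z)=\Vert s\Vert_{L^2(\Sigma_z)}$ and $\psi=(1+\phi^2)^{1/2}$. Since
$\Psi(t)\ge1/(1+|t|)$ we have $Q_f\ge c|d_{B_z}s|^2/(1+2|s|)$. The Sobolev-Poincar\'e
inequality for the irreducible flat connections $B_z$, followed by H\"older's
inequality, gives
$$ \phi^2\le C\Vert d_{B_z}s\Vert^2_{L^{4/3}}
\le C\,\big\Vert1+2|s|\big\Vert_{L^2}\int_{\Sigma_z}Q_f
\le C\psi\int_{\Sigma_z}Q_f .$$
Now integrate \eqref{bochner} over the fibers. By \eqref{kato} we have
$|d\phi^2|^2\le8\phi^2\int_{\Sigma_z}Q_b$. Together with Lemma \ref{adapted} (a) this
yields
$$ \Delta_b\psi=\frac{\Delta_b\phi^2}{2\psi}-\frac{|d\phi^2|^2}{4\psi^3}
\ge c\rho\,\frac{\phi^2}{1+\phi^2}-C|du|^2 .$$
Near a base point, $\psi+2\sqrt N\,l_z\log|w|$ is bounded above by Proposition
\ref{base} (c), and its Laplacian is bounded below. By the removal of singularities
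for subharmonic functions, we have as distributions on $S^2$
\begin{equation}\label{scalar}
\Delta_b\psi\ge c\rho\,\frac{\phi^2}{1+\phi^2}-\mu,\qquad
\mu=C|du|^2+C\sum_zl_z\delta_z .
\end{equation}
By our choice of $\nu$ and Proposition \ref{base} (b), $u$ has energy at most $e+1$
and $\sum l_z\le e$. So the total mass of $\mu$ is at most a constant $m=m(e)$.

Suppose that $\rho\ge4m/c$. Integrating \eqref{scalar} shows that $\phi\le1$ on a set
of area at least $1/2$. The measure $\Delta_b\psi$ has integral zero and negative part
of mass at most $m$, so its total variation is at most $2m$. By Green's formula $\psi$
differs from its mean by at most $Cm$ in $L^1$. These two facts bound the mean, and so
$$ \Vert s\Vert_{L^1(X)}\le\int_{S^2}\psi\le C(1+m) .$$
Finally, \eqref{bochner} and \eqref{kato} give on $D\times\Sigma$ the pointwise
inequality
$$ (\Delta_b+\rho\Delta_f)(1+|s|^2)^{1/2}\ge-C|du|^2 .$$
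The local maximum principle \cite[Theorem 9.20]{GT} bounds the supremum over
$D'\times\Sigma$ by the $L^1$ norm of the function and the $L^4$ norm of the
right-hand side. Since $p=8$, this is the claim.
\end{proof}

\section{The adiabatic limit and the ring isomorphism}

The order of choices matters. The term $\nu$ has already been fixed. We next fix
$\rho$, and only then let $T$ grow.

\subsection{Lifting maps to instantons}

\begin{proposition}\label{lift}
Let $\rho$ be sufficiently large, $T\ge1$, and $u\in\M_\nu$.
\begin{enumerate}
\item {\rm (Existence and uniqueness)} Up to unitary gauge equivalence there is a
unique adapted connection $A_u$ on $E_e$ with underlying map $u$ and
$\Lambda F_{A_u}=0$. It is a $T$-instanton.
\item {\rm (Transversality and signs)} The point $A_u$ is transversally cut out by
\eqref{ASD} and the conditions $\pi(A_{p_j})\in Z_j$. Its sign for the complex
orientation equals the sign of $u$.
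\end{enumerate}
\end{proposition}

\begin{proof}
(a) Let $B$ be the fiberwise flat adapted connection given by Lemma \ref{adapted}
(b). In this paragraph we use H\"older norms for the metric in which $S^2$ has area
$\rho$. For $\rho\ge1$ this metric and the connection $B$ have uniformly bounded
geometry. For small trace-free Hermitian $\xi$,
$$ i\Lambda F_{e^\xi(B)}=i\Lambda F_B+d_B^*d_B\xi+R(\xi), $$
where $\Vert\Lambda F_B\Vert_{C^{0,\alpha}}=O(\rho^{-1})$. The map
$R:C^{2,\alpha}\to C^{0,\alpha}$ vanishes to second order at $0$, with second
derivative bounded independently of $\rho$.

Suppose that $d_B^*d_B\xi=f$. At a maximum of $z\mapsto\Vert\xi\Vert_{L^2(\Sigma_z)}$
we have
$$ c\Vert\xi\Vert^2_{L^2(\Sigma_z)}\le\Vert d_{B_z}\xi\Vert^2_{L^2(\Sigma_z)}
\le\int_{\Sigma_z}\langle f,\xi\rangle .$$
Schauder estimates on the products of unit disks with $\Sigma$ then give
$\Vert\xi\Vert_{C^{2,\alpha}}\le C\Vert f\Vert_{C^{0,\alpha}}$ with $C$ independent of
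$\rho$. So $d_B^*d_B$ is uniformly invertible, and the contraction principle gives
$\xi=O(\rho^{-1})$ such that $A_u=e^\xi(B)$ has $\Lambda F=0$. As $\M_\nu$ is finite,
one $\rho$ works for all $u$. For large $\rho$ we have $\sup|s|<1$, so $h_T=h_\nu$ near
$A_u$, and $A_u$ is a $T$-instanton by \eqref{class}.

For uniqueness, two solutions in one complex orbit correspond to metrics $H_1$ and
$H_1e^t$ for the same $\dbar$-operator. Integrating the analog of \eqref{bochner} for
these two metrics shows that $t$ is parallel. Since the fibers are stable, $t=0$.

(b) Let $L$ be the derivative of $F^{0,2}-h_\nu$ at $A=A_u$. By equivariance
\begin{equation}\label{complex}
\Omega^0(\on{End}_0E)\xrightarrow{\ \dbar_A\ }\Omega^{0,1}(\on{End}_0E)
\xrightarrow{\ L\ }\Omega^{0,2}(\on{End}_0E)
\end{equation}
is a complex. The K\"ahler identities identify the linearization of \eqref{ASD}, with
gauge fixing, with $(\dbar_A^*,L)$. By \eqref{class} we have
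$[F^{0,2}-h_\nu]=\dbar u-\nu(z,u)$ for all nearby connections. So passing to fiber
cohomology is a surjective complex-linear chain map from \eqref{complex} to the
linearization
$$ D_u:\Omega^0(u^*T\N)\to\Omega^{0,1}(u^*T\N) $$
of \eqref{CR}. Its kernel is
$$ \Omega^0\to\dbar_f\Omega^0\oplus\Omega^0d\bar z\to d\bar z\wedge\dbar_f\Omega^0 .$$
This is acyclic, because $\dbar_f$ is injective and $L$ equals $\dbar_f$ on
$\Omega^0d\bar z$. So $(\dbar_A^*,L)$ and $D_u$ have the same kernel and cokernel,
compatibly with evaluation at the $p_j$. Transversality follows from Proposition
\ref{generic}.

Write $L=L'+L''$ and $D_u=D'+D''$ as sums of complex-linear and anti-linear parts. The
anti-linear parts are compact. Since $\dbar_A$ and the chain map are complex-linear, the
previous paragraph applies to $L'+tL''$ and $D'+tD''$ for all $t\in[0,1]$. It identifies
their determinant lines continuously in $t$, and complex-linearly at $t=0$. On both sides
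the orientation is defined by such a deformation, so the signs agree.
\end{proof}

\subsection{Removing the truncation}

Fix $\rho$ large enough for Lemma \ref{stablefiber} and Propositions \ref{apriori} and
\ref{lift}. A {\em constrained ideal $T$-instanton} consists of points
$x_1,\ldots,x_b\in X$, $b\ge0$, and a $T$-instanton $A$ on $E_{e-Nb}$, such that
$A_{p_j}$ lies in the set $V_j$ of Example \ref{carrier} whenever $\Sigma_{p_j}$
contains none of the $x_i$.

\begin{proposition}\label{onto}
For $T$ sufficiently large, every constrained ideal $T$-instanton has $b=0$ and is gauge
equivalent to $A_u$ for some $u\in\M_\nu$.
\end{proposition}

\begin{proof}
Consider a sequence of constrained ideal $T_i$-instantons with $T_i\to\infty$. It
suffices to show that the conclusion holds along a subsequence. Let $u_i$ be the
underlying maps. For $z\in S^2$ let $l_i(z)$ be the length of $z$ (zero if it is not a
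base point) plus $N$ times the number of the points $x_1,\ldots,x_b$ on $\Sigma_z$. By
Proposition \ref{base},
$$ \deg u_i+\sum_zl_i(z)=e,\qquad u_i(z)\in Y_{l_i(z)}\ \text{ if }l_i(z)>0, $$
and $u_i(p_j)\in Z_j$ if $l_i(p_j)=0$. The maps have bounded energy and $|\dbar u_i|$ is
bounded. Pass to a subsequence for which the energy densities converge as measures and
the divisors $l_i$ converge. Let $S$ be the finite set consisting of the support of the
limit divisor and the atoms of mass at least one of the limit measure.

We claim that $u_i$ is bounded in $L^p_1$ near each $z_0\notin S$. Choose $\eta>0$ so that
every subset of $\N$ of diameter at most $\eta$ lies well inside one of finitely many
holomorphic charts. Let $r_i(z)$ be the largest radius of a disk about $z$ whose image
under $u_i$ has diameter at most $\eta$. If $r_i(z_0)$ is bounded below, the claim is the
Calder\'on-Zygmund estimate in a chart. Otherwise, Hofer's lemma \cite[Lemma 4.6.4]{MS}
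applied to $1/r_i$ gives points $z_i\to z_0$ with $r_i(z_i)\to0$ such that
$r_i\ge r_i(z_i)/2$ on disks about $z_i$ of radius $R_ir_i(z_i)$, $R_i\to\infty$. By the
same estimate the maps $u_i(z_i+r_i(z_i)w)$ subconverge, locally uniformly and weakly in
$L^p_{1,\on{loc}}$, to a non-constant holomorphic map $\C\to\N$ of finite energy. This
map has energy at least one, so $z_0\in S$, a contradiction.

By Proposition \ref{apriori} the endomorphisms $s_i$ are now uniformly bounded over each
compact subset of $S^2-S$. Since $T_i\to\infty$, the truncation factor equals one there
for large $i$, and $u_i$ solves \eqref{CR} there. So a subsequence converges smoothly on
compact subsets of $S^2-S$ to a finite energy solution $u$ of \eqref{CR}. By removal of
singularities for its graph, $u$ extends to $S^2$.

For $z\in S$ let $m(z)>0$ be the sum of the energy concentrating at $z$ and the
multiplicity of $z$ in the limit divisor. Put $m(z)=0$ for $z\notin S$. Since
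$|\dbar u_i|$ is bounded, the forms $u_i^*\omega$ have the same atoms in the limit as the
energy densities. Hence
$$ \deg u+\sum_zm(z)=e .$$
Near $p_j$ the maps $u_i$ are holomorphic, so Gromov compactness applies there and
$l_j:=m(p_j)$ is an integer. There are three cases.
\begin{enumerate}
\item If $l_j=0$, then $u(p_j)\in Z_j$.
\item If energy concentrates at $p_j$, then $u(p_j)$ lies on a non-constant holomorphic
sphere of degree at most $l_j$. So $u(p_j)\in Y_{l_j}$ by Lemma \ref{defect} (b).
\item If $l_j>0$ and no energy concentrates, then $u_i\to u$ uniformly near $p_j$, and
$u_i$ maps points converging to $p_j$ into $Y_{l_j}$. Again $u(p_j)\in Y_{l_j}$.
\end{enumerate}
The sum $l_0$ of the remaining $m(z)$ is a non-negative integer. By Proposition
\ref{generic} (a) all of $l_0,\ldots,l_k$ vanish, that is, $S$ is empty.

Thus for large $i$ we have $b=0$, there are no base points, and the truncation factor is
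identically one. So $u_i\in\M_\nu$, and the instanton is $A_{u_i}$ by Proposition
\ref{lift} (a).
\end{proof}

\begin{theorem}\label{adiabatic} {\rm (Donaldson invariants equal Gromov-Witten
invariants)} For admissible generators $a_1,\ldots,a_k$ of total degree $2n+4e$,
$$ D_e(a_1,\ldots,a_k)=\langle a_1,\ldots,a_k\rangle_e .$$
\end{theorem}

\begin{proof}
By Proposition \ref{invariance} we may compute $D_e$ using $h_T$, with $T$ as in
Proposition \ref{onto}, and the carriers of Example \ref{carrier}. As the holonomy
perturbation tends to zero, points of $M_e\cap V_1\cap\cdots\cap V_k$ subconverge to
constrained ideal $T$-instantons. These are the points $A_u$, $u\in\M_\nu$, and they are
transversally cut out. So for a small holonomy perturbation there is exactly one point
of the intersection near each $A_u$, and there are no others. Near such a point the
$\tilde a_j$ are Thom classes, so by Proposition \ref{lift} (b) it contributes the sign
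of $u$. The result follows from Proposition \ref{generic} (b).
\end{proof}

\subsection{The isomorphism of rings}

It remains to compare the complex orientation with the one used in Floer theory.

\begin{lemma}\label{signs}
There are signs $\sigma_0,\sigma$, depending only on $g,N,d$, such that
$$ \tau_I(y^{-e}a_1\cdots a_k)=\sigma_0\,\sigma^e\,D_e(a_1,\ldots,a_k) $$
for all $e\ge0$ and all admissible generators of total degree $2n+4e$.
\end{lemma}

\begin{proof}
Let $j\ge0$ satisfy $\varepsilon^j=y^{-e}$, that is, $e\equiv dj\pmod N$. By Theorem
\ref{floer} (c) the two invariants differ by the sign $\sigma(j,e)$ comparing the glued
orientation of the determinant line with the complex orientation. All the bundles in
question are related to the one with $(j,e)=(0,0)$ by two operations in the neck:
inserting the cylinder that defines $\varepsilon$, and adding an instanton. By excision
\cite[Section 7.1]{DK}, each operation tensors the determinant line with that of a fixed
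operator of even index. Both orientations are compatible with this identification, so
each operation multiplies $\sigma(j,e)$ by a fixed sign. Hence $\sigma(j,e)/\sigma(0,0)$
is a character of the lattice $\{(j,e):e\equiv dj\pmod N\}$.

By Theorem \ref{adiabatic} the invariant $D_0$ is the intersection pairing of $\N$, and
so is non-zero. Since $\varepsilon^N=1$, the character is trivial on $(N,0)$. It
therefore depends only on $e$.
\end{proof}

\begin{theorem}\label{main} {\rm (Floer ring equals quantum cohomology)}
Let $g\ge2$, $N\ge2$ and $\gcd(N,d)=1$. There is a unique isomorphism of
$\Z/4N$-graded algebras
$$ \kappa:V^N_{g,d}\to QH(\N)/\big((\sigma q)^N-1\big) $$
with $\kappa(y)=\sigma q$ and $\kappa(a)=a$ for every admissible generator $a$.
\end{theorem}

\begin{proof}
Denote the target by $QH_\sigma$. Let $R$ be the free supercommutative algebra on the
admissible generators over $\C[y]/(y^N-1)$. The map $R\to V^N_{g,d}$ is surjective by
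Lemma \ref{generate} and Theorem \ref{floer} (a). The map $R\to QH_\sigma$ with
$y\mapsto\sigma q$ is surjective by Lemma \ref{generate} and induction on the degree.

Define a trace on $QH_\sigma$ by
$$ \tau_Q\Big(\sum_{i=0}^{N-1}(\sigma q)^ix_i\Big)=\int_\N x_0,\qquad x_i\in H(\N,\C) .$$
It is non-degenerate by Poincar\'e duality. On a monomial $y^ia_1\cdots a_k\in R$ both
$\tau_I$ and $\tau_Q$ vanish unless the $a_j$ have total degree $2n+4e$ with $e\ge0$ and
$i+e\equiv0\pmod N$. In that case $\tau_Q$ takes the value
$\sigma^e\langle a_1,\ldots,a_k\rangle_e$. By Theorem \ref{adiabatic} and Lemma
\ref{signs}, $\tau_I=\sigma_0\tau_Q$ on $R$.

Since both traces are non-degenerate, the two surjections have the same kernel, namely
$\{x\in R:\tau_Q(xx')=0\text{ for all }x'\in R\}$.
\end{proof}

\begin{corollary}
The algebra $V^N_{g,d}/(\varepsilon-1)$ is isomorphic to the quantum cohomology of $\N$
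at $q=1$.
\end{corollary}

\begin{proof}
Theorem \ref{main} identifies it with the specialization at $q=\sigma$. Multiplying the
classes of degree $m$ by $t^m$, where $t^4=\sigma$, identifies this with the
specialization at $q=1$.
\end{proof}

\begin{remark}
\begin{enumerate}
\item {\rm (The exceptional generator)} In the exceptional case $\kappa(\beta_N)$ agrees
with $\beta_N$ up to quantum corrections. The dimension count in Lemma \ref{defect} (a)
then allows a line to bubble off at a marking carrying $\beta_N$. For $N=g=2$ such a
correction does occur \cite{Mu2}.
\item {\rm (Other mapping tori)} The proof uses the product K\"ahler structure on
$S^2\times\Sigma$. It does not treat general mapping tori, which in rank two are covered
by \cite{DS}, \cite{Sa}.
\end{enumerate}
\end{remark}

\end{document}
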